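# On Deterministic Euclidean TSP in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes a $(1+\varepsilon)$-approximate traveling salesman tour of $n$ points in $\mathbb R^d$ in $2^{O(1/\varepsilon^{d-1})}n$ time, for every fixed $d\ge2$. This settles an open problem of Kisfaludi-Bak, Nederlof and Węgrzycki, restated by Mömke and Zhou. Earlier deterministic algorithms with this dependence on $\varepsilon$ are slower by a factor of about $n^d$.

The algorithm replaces Arora's random shift by $O(1/\varepsilon)$ shifted Z-orders, of the kind that underlie locality-sensitive orderings. The technique also gives (i) a deterministic data structure that maintains the $(1+\varepsilon)$-approximate tour length under insertions and deletions, and (ii) a deterministic $O(n\log n)$-time approximation scheme for Euclidean minimum-weight perfect matching.

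## 1. Preface

The standard way to approximate a traveling salesman tour in the plane starts by laying a quadtree over the points. One argues that some near-optimal tour crosses each cell boundary in one of few ways, and finds the best such tour by dynamic programming. The argument fails when cell boundaries run along the tour, so the quadtree is shifted at random. The usual way to remove the randomness is to try all of the roughly $n^2$ shifts.

For proximity problems there is a much cheaper substitute. Chan, Har-Peled and Jones [CHJ20] showed that a constant number of orderings, each read off a shifted quadtree, serve all pairs of points. Whichever pair one cares about, some ordering treats it well.

A tour, however, consists of $n$ pairs, and one quadtree must serve them all. We therefore need each pair to be treated well by *nearly all* of the orderings, and we need a cheap repair for the exceptions. The first requirement is met by taking a few more shifts. For the second, we send the exceptional edges along a crude network whose weight is within a constant factor of the optimum. Unlike the optimal tour, this network is known to the algorithm, so the whole family of quadtrees can be slid into a position that suits it.

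## 2. Introduction

**Approximation schemes for Euclidean TSP.** Arora [Aro98] and Mitchell [Mit99] gave the first approximation schemes. Rao and Smith [RS98] reduced the running time to $O(n\log n)$ for fixed $\varepsilon$, and Bartal and Gottlieb [BG13] made it linear using randomization.

Kisfaludi-Bak, Nederlof and Węgrzycki [KNW25] improved the dependence on $\varepsilon$ to $2^{O(1/\varepsilon^{d-1})}$, and proved that a smaller order of exponent would contradict Gap-ETH. (Nothing below relies on that hypothesis; see [Bar26] for its current status.) They asked for an "ideal" algorithm, one that is deterministic and runs in $2^{O(1/\varepsilon^{d-1})}n$ time. Mömke and Zhou [MZ24] reached this bound with a randomized algorithm and left the deterministic case open. See Table 2.1.

**Shifting.** Chan [Cha98] showed that, among about $d+1$ diagonal shifts of a quadtree, one puts any given pair of points in a cell of size proportional to their distance. Feige and Krauthgamer [FK97] have a related construction. The locality-sensitive orderings of [CHJ20] build on these shifts, and represent a pair by two tiny subcells of its common cell. A small family of quadtrees was also used to derandomize geometric bipartite matching [ACRX22].

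For TSP, Rao and Smith choose a shift deterministically by inspecting a light $(1+\varepsilon)$-spanner. The weight of that spanner grows polynomially in $1/\varepsilon$, and this factor ends up in the exponent.

**Main new technique: a family of shifts with a common offset.** We use $O(1/\varepsilon)$ diagonal shifts, all translated by one offset. For every offset, each tour edge is badly cut in only an $O(\varepsilon)$ fraction of the shifts. An edge that is not badly cut is represented by a pair of subcells, as in [CHJ20].

Badly cut edges are rare, so each can afford a constant-factor detour. We route them through a *backbone* graph whose quality does not depend on $\varepsilon$. The offset is chosen bit by bit, so that the backbone can cheaply be made to cross each cell boundary in few places. Thus the shifts take care of the unknown tour, and the offset takes care of the known backbone.

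Several ingredients are borrowed. Patching a light graph is from [RS98], and taking guidance from a constant-factor solution is from [MZ24]. Separate treatment of badly cut objects appears in [Coh20, MZ24]. Trading the number of crossings against their precision is from [KNW25], as is the use here of the rank-based method of [BCKN15].

**Applications.**

(A) *Euclidean TSP.* Theorem 4.2 gives the deterministic $2^{O(1/\varepsilon^{d-1})}n$-time scheme. To our knowledge, no deterministic linear-time scheme has been published with any dependence on $\varepsilon$.

(B) *Dynamic TSP.* For points in $\{0,\dots,\Delta-1\}^d$, Theorem 4.3 maintains a $(1+\varepsilon)$-approximation of the optimal tour length in $2^{O(1/\varepsilon^{d-1})}\log^4\Delta$ amortized time per update. It is deterministic, so updates may depend on earlier answers. The closest earlier result we know is a randomized data structure for Steiner trees [CGJWX23].

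(C) *Minimum-weight perfect matching.* Hougardy and Tammemaa [HT24] asked what ratio is achievable deterministically in $O(n\log n)$ time, and obtained $O(n^{0.206})$ in the plane. Theorem 4.6 achieves $1+\varepsilon$ in every fixed dimension; see Table 2.2. Our dependence on $\varepsilon$ is exponential, whereas that of [Vai89, VA99] is polynomial.

| reference | running time | deterministic |
|---|---|---|
| [Aro98] | $n(\log n)^{O(1/\varepsilon^{d-1})}$ | no |
| [RS98] | $(1/\varepsilon)^{O(1/\varepsilon^{d-1})}n\log n$ | no |
| [RS98] | $2^{\mathrm{poly}(1/\varepsilon)}n\log n$ | yes |
| [BG13] | $2^{\mathrm{poly}(1/\varepsilon)}n$ | no |
| [KNW25] | $2^{O(1/\varepsilon^{d-1})}n\log n$ | no |
| [KNW25], trying all shifts | $2^{O(1/\varepsilon^{d-1})}n^{d+1}\log n$ | yes |
| [MZ24] | $2^{O(1/\varepsilon^{d-1})}n$ | no |
| Theorem 4.2 | $2^{O(1/\varepsilon^{d-1})}n$ | yes |

*Table 2.1: Approximation schemes for TSP in $\mathbb R^d$.*

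| reference | ratio | running time | deterministic |
|---|---|---|---|
| [Vai89] | $1+\varepsilon$ | $n^{3/2}\log^{O(1)}n$ | yes |
| [VA99] | $1+\varepsilon$ | $n\log^6n$ | no |
| [RS98] | $O(1)$ | $n\log n$ | no |
| [HT24] | $O(n^{0.206})$ | $n\log n$ | yes |
| Theorem 4.6 | $1+\varepsilon$ | $n\log n$ | yes |

*Table 2.2: Minimum-weight perfect matching in the plane, for fixed $\varepsilon$.*

**Computational model and assumptions.** As in [BG13, MZ24], we use a real RAM with the floor function. Some such operation is needed, since there is an $\Omega(n\log n)$ lower bound for algebraic computation trees [DKS97]. Distances are evaluated in constant time. Floors and bitwise operations are applied only to numbers of magnitude polynomial in $n/\varepsilon$ (in Section 4.2, in $\Delta/\varepsilon$).

The dimension $d\ge2$ is fixed, $\varepsilon\in(0,1/2]$, and hidden constants depend only on $d$. We write $|pq|$ for Euclidean distance and $w(\cdot)$ for total length. Logarithms are base 2.

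## 3. Shifts with a common offset

In this section, $\Delta=2^h$ with $h\ge1$, and $P\subseteq\{0,\dots,\Delta-1\}^d$ is a nonempty set whose shortest tour has length $\tau$. The accuracy parameter $r\ge2$ is a power of two, and $m=r+1$.

### 3.1. Shifted quadtrees and their orderings

**Definition 3.1.** Let $v\in\mathbb R^d$. For an integer $i\le h$, possibly negative, the *cells of level $i$* are the cubes $v+2^i(z+[0,1)^d)$, for $z\in\mathbb Z^d$. The *nodes* of the quadtree with shift $v$ are the nonempty cells of levels $0,\dots,h$, together with a root. The root is a cube of side $2\Delta$ that contains $P$ and consists of $2^d$ cells of level $h$.

Visiting children in a fixed order gives the Z-order of $P$. The *representative* $\mathrm{rep}(\Box)$ of a nonempty cell is its first point in this order. A *tree edge* joins the representative of a node to that of its parent, when the two differ.

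A cell of level at most $0$ contains at most one point. Representatives are *nested*: the representative of a cell also represents every smaller cell containing it.

**Observation 3.2.** *(A) Two points in a common cell of side $\ell$ are joined by a walk of tree edges of length $O(\ell)$. (B) If a tree edge has exactly one endpoint in a node $\Box$, then that endpoint is $\mathrm{rep}(\Box)$.*

*Proof.* For (A), climb from both points to the representative of the cell. The lengths are bounded by a geometric series.

For (B), the parent defining the edge meets $\Box$ but is not contained in it, so it is strictly larger than $\Box$. Hence the endpoint in $\Box$ represents a node containing $\Box$, and nesting applies. ∎

Given an *offset* $t\in\{0,\dots,\Delta-1\}^d$, let $\mathcal T_s$, for $s=0,\dots,m-1$, be the quadtree with shift
$$t+\frac{s\Delta}{m}(1,\dots,1).$$
The next lemma is the shifting argument of [Cha98, CHJ20], used to count the bad shifts.

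**Lemma 3.3.** *For any offset, any points $p,q$, and any $i\le h$, the fraction of the trees $\mathcal T_s$ in which $p$ and $q$ lie in different cells of level $i$ is at most $d\,(1/m+|pq|/2^i)$.*

*Proof.* In coordinate $k$, the hyperplanes of level $i$ of $\mathcal T_s$ are at positions $t_k+(2^i/m)(2^{h-i}s+mz)$, for $z\in\mathbb Z$. Since $m$ is odd, the map $(s,z)\mapsto 2^{h-i}s+mz$ is a bijection onto $\mathbb Z$. So the positions form a progression with gap $2^i/m$, and each term belongs to exactly one tree. At most $1+m|pq|/2^i$ terms lie between $p_k$ and $q_k$. Now sum over $k$. ∎

### 3.2. A light backbone

A *2-spanner* of $P$ is a graph on $P$ in which every pair $p,q$ is joined by a path of length at most $2|pq|$. We use the following known result in the analysis only.

**Lemma 3.4** ([DNS95, BLW19]). *Every finite set in $\mathbb R^d$ has a 2-spanner whose weight is $O(1)$ times that of its minimum spanning tree.*

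In this subsection, cells and representatives refer to the *unshifted* quadtree, with $v=0$. Two cells of the same level *touch* if their closures meet. In particular, a cell touches itself.

**Definition 3.5.** The *backbone* $G$ is the following graph on $P$. For each $0\le i\le h$, consider every two distinct, touching, nonempty cells of level $i$. Let $a$ and $b$ be their representatives, with $a$ first in the Z-order.

A *chain* is a sequence of nonempty cells of level $i-1$, from the one containing $a$ to the one containing $b$, in which consecutive cells touch and every cell meets the ball of radius $4\sqrt d\,2^i$ around $a$. If there is no chain, we add the edge $ab$ to $G$.

Let $\gamma=\lceil\log(2\sqrt d)\rceil$. A *$j$-hub* is the representative of an unshifted cell of level $j-\gamma$. A cube of side $O(2^j)$ contains $O(1)$ $j$-hubs.

**Lemma 3.6.** *The backbone has the following properties.*

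*(A) Any $p,q\in P$ are joined by a path in $G$ that stays within distance $28\sqrt d\,|pq|$ of $p$.*

*(B) $w(G)=O(\tau)$.*

*(C) Both endpoints of an edge longer than $2^j$ are $j$-hubs.*

*(D) Whether a pair at distance at most $2^j$ is an edge depends only on the points within distance $O(2^j)$ of it.*

*Proof.* (A) We show by induction on $i\ge-1$ that if $p$ and $q$ lie in touching cells of level $i$, then some path between them stays within $14\sqrt d\,2^i$ of $p$. For $i=-1$, integrality forces $p=q$.

Let $i\ge0$. We construct a sequence of points from $p$ to $q$ in which consecutive points are adjacent in $G$, or lie in touching cells of level $i-1$. Any two children of a cell touch, so if $p$ and $q$ share a cell of level $i$, the sequence $p,q$ works. Otherwise, go from $p$ to the representative of its cell, then to the representative of the cell of $q$, and then to $q$. The middle step uses either the edge $ab$, or one point from each cell of a chain.

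All these points are within $7\sqrt d\,2^i$ of $p$. Applying the induction hypothesis to consecutive points gives a path within $7\sqrt d\,2^i+14\sqrt d\,2^{i-1}=14\sqrt d\,2^i$ of $p$. For $p\ne q$, the claim follows by choosing $i$ with $2^{i-1}<\|p-q\|_\infty\le2^i$.

(B) Let $G^*$ be the spanner of Lemma 3.4. An edge $ab$ added at level $i$ has length at most $2\sqrt d\,2^i$. So $G^*$ has a path from $a$ to $b$ of length at most $4\sqrt d\,2^i$. If all edges of this path had length at most $2^{i-1}$, the cells of its vertices would form a chain.

The path therefore contains an edge $f$ with $2^{i-1}<|f|\le4\sqrt d\,2^i$, and we charge $ab$ to $f$. A given $f$ is charged from $O(1)$ levels, by $O(1)$ nearby pairs of cells per level. Each charge is $O(|f|)$. Hence $w(G)=O(w(G^*))=O(\tau)$.

(C) Such an edge was added at a level $i>j-\gamma$, and representatives are nested.

(D) An edge added at level $i$ is longer than $2^{i-1}$, since otherwise the cells of its endpoints form a chain. So only levels $i\le j$ matter, and the rule at level $i$ inspects a region of diameter $O(2^i)$. ∎

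### 3.3. Choosing the offset

Order the edges of $G$ by length, breaking ties lexicographically. From now on, cells and representatives refer to a tree $\mathcal T_s$. We omit $s$ from the notation when it is clear.

**Definition 3.7.** For $0\le j\le h$, let $X_j$ be the set of edges of $G$ of length at most $2^j$ whose endpoints lie in different cells of level $j$. Two edges of $X_j$ are in the same *bundle* if they join the same pair of cells of side $2^j/r$. The first edge of a bundle is its *leader*. Let $\Lambda_j$ be the set of leaders, and let $\Lambda_{-1}=\emptyset$.

The *candidates* at level $j$ are the edges of $X_j$ that belong to $\Lambda_{j-1}$ or are longer than $2^{j-1}$. A candidate that is not in $\Lambda_j$ is *dropped at level $j$*. An edge that is never dropped *survives*.

Suppose $e\in X_j$ has length at most $2^{j-1}$. Then $e\in X_{j-1}$, and its bundle at level $j-1$ is contained in its bundle at level $j$. Consequently every leader is a candidate, so $\Lambda_j$ can be computed from the candidates alone. Also, by induction on $j$, a surviving edge that belongs to $X_j$ belongs to $\Lambda_j$.

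**Lemma 3.8.** *For any cell $\Box$ of level $j$, only $O(r^{d-1})$ edges of $\Lambda_j$ have an endpoint in $\Box$.*

*Proof.* Such a leader of length at most $2^j/r$ joins two touching cells of side $2^j/r$, on opposite sides of the boundary of $\Box$. There are $O(r^{d-1})$ such pairs, each with at most one leader.

Now let $j-\log r\le i<j$. A leader with length in $(2^i,2^{i+1}]$ joins two $i$-hubs that are within $2^{i+1}$ of each other and of the boundary of $\Box$. There are $O(2^{(j-i)(d-1)})$ such pairs. As $d\ge2$, these bounds sum to $O(r^{d-1})$. ∎

Write $t=\sum_{j=0}^{h-1}2^jb_j$, with $b_j\in\{0,1\}^d$. The cells of level at most $j$ depend only on $b_0,\dots,b_{j-1}$, and so does $\Lambda_j$. Let $\chi_j(e)$ be the number of coordinates in which a hyperplane of level $j$ separates the endpoints of $e$. For $0\le j<h$, define
$$\xi_j=\frac{2^j}{m}\sum_{s}\ \sum_{e\in\Lambda_j}\bigl(2\chi_{j+1}(e)-\chi_j(e)\bigr).$$
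This quantity depends on the offset only through $b_0,\dots,b_j$. The offset is *balanced* if $\sum_j\xi_j\le\tau$.

**Lemma 3.9.** *For any $b_0,\dots,b_{j-1}$, one of the $2^d$ values of $b_j$ gives $\xi_j\le0$.*

*Proof.* An edge $e\in\Lambda_j$ has length at most $2^j$. So in each coordinate, at most one hyperplane of level $j$ separates its endpoints. That hyperplane also has level $j+1$ for exactly one of the two values of the corresponding bit of $b_j$. Thus the average of $2\chi_{j+1}(e)$ over $b_j$ is $\chi_j(e)$, and the average of $\xi_j$ is zero. ∎

**Lemma 3.10.** *Suppose the offset is balanced. Then each $\mathcal T_s$ has a set $W_s$ of tree edges, with $\frac1m\sum_sw(W_s)=O(\tau/r)$, for which the following holds. The endpoints of every edge $e$ of $G$ are joined by a walk made of edges of $W_s$ and a single surviving edge, whose length is at most $|e|$.*

*Proof.* Whenever an edge is dropped at level $j$, connect each of its endpoints to the corresponding endpoint of its leader by tree edges, and put these edges in $W_s$. By Observation 3.2, this adds weight $O(2^j/r)$.

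To obtain the walk for $e$, repeatedly replace a dropped edge by its leader and the two connections. Each replacement moves to an earlier edge, so the process ends at a surviving edge no longer than $e$.

It remains to bound the weight. Let $\mu_j$ be the number of edges dropped at level $j$, averaged over $s$. Let $G_j$ be the set of edges of $G$ with length in $(2^{j-1},2^j]$. Put
$$\Psi_j=\frac{2^j}{m}\sum_s\sum_{e\in\Lambda_j}\chi_j(e),\qquad \Psi_{-1}=\xi_{-1}=0.$$

Consider the sum of $2^j\chi_j(e)$ over the candidates at level $j$, averaged over $s$. It is at least $\Psi_j+2^j\mu_j$, because each dropped edge has $\chi_j(e)\ge1$. On the other hand, the edges of $\Lambda_{j-1}$ contribute $\Psi_{j-1}+\xi_{j-1}$ to it, and each edge $e\in G_j$ contributes at most $d2^j\le2d|e|$. Therefore
$$\Psi_j+2^j\mu_j\le\Psi_{j-1}+\xi_{j-1}+2d\,w(G_j).$$
Summing over $j=0,\dots,h$ gives $\sum_j2^j\mu_j\le\tau+2d\,w(G)=O(\tau)$. The average weight of $W_s$ is $O(\sum_j2^j\mu_j/r)=O(\tau/r)$. ∎

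### 3.4. Portal sets

A set of directed edges is *2-optimal* if every two of its edges $(p,q)$ and $(p',q')$ satisfy
$$|pq|+|p'q'|\le|pp'|+|qq'|.$$
A shortest tour, oriented along the cycle, is 2-optimal. So is a minimum-weight perfect matching with any orientation. In both cases, a violation would give an improving exchange.

Packing bounds of the following kind are known [CKT99, BBKK23]. Appendix A.1 has a proof.

**Lemma 3.11.** *There is a constant $\kappa$ such that, for any 2-optimal set and any cube of side $a$, at most $\kappa$ edges longer than $a$ have an endpoint in the cube.*

**Definition 3.12.** Let $c_0=2^{\gamma+1}\ge4\sqrt d$. Let $\Box$ be a non-root node of level $i$ and side $\ell$. For $u\in\{1,2,4,\dots,r\}$, a *$u$-block* is a subcell of $\Box$ of side $\ell/u$ whose distance to the boundary of $\Box$ is at most $2\ell/u$. The *sites* of a $u$-block are the representatives of its nonempty subcells of side $u\ell/(c_0r^2)$.

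A *portal set* of $\Box$ consists of:

1. the point $\mathrm{rep}(\Box)$;
2. any of the $i$-hubs in $\Box$;
3. any of the endpoints in $\Box$ of edges of $\Lambda_i$; and
4. at most $\kappa$ sites of each $u$-block, for each $u$.

The only portal set of the root consists of its representative.

**Lemma 3.13.** *A node has $2^{O(r^{d-1})}$ portal sets, each of size $O(r^{d-1})$.*

*Proof.* By Lemma 3.8, items 1–3 select from $O(r^{d-1})$ points. There are $O(u^{d-1})$ $u$-blocks, which gives the size bound. Each has at most $(c_0r^2/u^2)^d$ sites. Writing $u=r/2^k$, the logarithm of the number of choices for item 4 is at most
$$\sum_{k\ge0}O\bigl((r/2^k)^{d-1}(k+1)\bigr)=O(r^{d-1}).\qquad∎$$

For a multigraph $F$ on $P$, let $\partial_F(\Box)$ consist of $\mathrm{rep}(\Box)$ and the points of $\Box$ that have a neighbor outside $\Box$. We say that $F$ *conforms* to $\mathcal T_s$ if no edge appears more than twice and $\partial_F(\Box)$ is a portal set for every node $\Box$.

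The next lemma applies the rank-based method [BCKN15]. It is proved in Appendix A.2.

**Lemma 3.14.** *Given $\mathcal T_s$ and its portal sets, a bottom-up dynamic program that spends $2^{O(r^{d-1})}$ time per node computes either of the following:*

*(A) a connected multigraph on $P$ with all degrees even;*

*(B) a multigraph on $P$ with a prescribed set of odd-degree vertices.*

*In each case, if a conforming multigraph of that kind exists, the output weighs no more than it.*

### 3.5. The result

**Theorem 3.15.** *Suppose the offset is balanced, and let $M$ be a 2-optimal set of edges on $P$. Then, for some $s$, there is a multigraph $F$ conforming to $\mathcal T_s$ such that:*

*(i) $F$ and $M$ have the same odd-degree vertices;*

*(ii) $F$ connects the endpoints of every edge of $M$; and*

*(iii) $w(F)\le w(M)+O\bigl((w(M)+\tau)/r\bigr)$.*

*Proof.* Fix $s$. We replace each edge $pq$ of $M$ by a walk from $p$ to $q$. Let $\lambda=|pq|$, and let $j\le h$ be the highest level at which $p$ and $q$ lie in different cells. They share a node of side $2^{j+1}$, so $\lambda\le\sqrt d\,2^{j+1}$. The edge is *badly cut* if $2^j\ge r\lambda$.

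*Badly cut edges.* Take the path of Lemma 3.6(A), and let $i=\lfloor\log\lambda\rfloor\le j$. The vertices of this path lie in $O(1)$ cells of level $i$, and its edges have length $O(\lambda)$. Contract each of these cells, and take a simple path from the cell of $p$ to the cell of $q$. It consists of $O(1)$ edges of $G$.

Join these edges to one another, and to $p$ and $q$, by tree edges inside the cells. Then replace each of them by its walk from Lemma 3.10. The result uses only tree edges and surviving edges. Its length, not counting edges of $W_s$, is $O(\lambda)$.

*The other edges.* Let $\delta$ be the largest power of two, possibly smaller than 1, with
$$\delta\le\frac{4^j}{r^2\lambda}.$$
Since $2^j<r\lambda$, we have $\delta<\lambda$ and $\delta<2^j$. Let $p'$ and $q'$ be the representatives of the cells of side $\delta$ containing $p$ and $q$. Go from $p$ to $p'$ by tree edges, take the *rounded edge* $p'q'$, and go from $q'$ to $q$ by tree edges. This walk has length at most $\lambda+O(\delta)$.

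Let $F_s$ be the union of all the walks, with multiplicities. While some edge appears at least three times, delete two copies of it. This preserves parities and connectivity, so (i) and (ii) hold.

*Weight.* The edges of $W_s$ contribute at most $2w(W_s)$, which is $O(\tau/r)$ on average over $s$.

Apply Lemma 3.3 to the lowest level whose side is at least $r\lambda$, if there is one. It shows that $pq$ is badly cut for at most a $2d/r$ fraction of the shifts. These shifts add $O(\lambda/r)$ to the average.

If $2^j<r\lambda$, then $1/m<\lambda/2^j$. So level $j$ separates $p$ and $q$ for at most a $2d\lambda/2^j$ fraction of the shifts. The average of $\delta$ is therefore at most
$$\sum_{j:\,2^j<r\lambda}\frac{2d\lambda}{2^j}\cdot\frac{4^j}{r^2\lambda}=\frac{2d}{r^2}\sum_{j:\,2^j<r\lambda}2^j=O(\lambda/r).$$
Summing over $M$ shows that (iii) holds on average, and hence for some $s$.

*Conformity.* Let $\Box$ be a non-root node of level $i$ and side $\ell$. Consider an edge of $F_s$ with exactly one endpoint in $\Box$. If it is a tree edge, that endpoint is $\mathrm{rep}(\Box)$. If it is a surviving edge longer than $\ell$, the endpoint is an $i$-hub. Any other surviving edge leaving $\Box$ is in $X_i$, and hence in $\Lambda_i$.

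What remains is a rounded edge with $p'\in\Box$ and $q'\notin\Box$. Here $\ell\le2^j$, since $p'$ and $q'$ share a node of side $2^{j+1}$. If $\delta\ge\ell$, then $p'=\mathrm{rep}(\Box)$ by nesting. So assume $\delta<\ell$, which implies $p\in\Box$ and $q\notin\Box$.

Let $u\ge1$ be the smallest power of two with $\lambda>\ell/u$. We have $u\le r$, because $\lambda>2^j/r\ge\ell/r$. Let $B$ be the cell of side $\ell/u$ containing $p$. There are two cases.

- If $u=1$, then $B=\Box$ is a 1-block and contains $p'$. From $\lambda\le\sqrt d\,2^{j+1}$ we get
$$\delta>\frac{4^j}{2r^2\lambda}\ge\frac{\ell}{4\sqrt d\,r^2}.$$
- If $u>1$, then $\lambda\le2\ell/u$. Since $pq$ leaves $\Box$, the cell $B$ is a $u$-block. Also $\delta$ is a power of two smaller than $2\ell/u$, so $\delta\le\ell/u$ and $p'\in B$. Finally,
$$\delta>\frac{4^j}{2r^2\lambda}\ge\frac{u\ell}{4r^2}.$$

In both cases $\delta\ge u\ell/(c_0r^2)$, so $p'$ is a site of $B$ by nesting. The edge $pq$ has an endpoint in $B$ and is longer than the side of $B$. By Lemma 3.11, at most $\kappa$ sites of $B$ arise in this way. Hence $\partial_{F_s}(\Box)$ is a portal set. ∎

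#### 3.5.1. Discussion

**Connection to locality-sensitive orderings.** Cells are intervals of the Z-order, so Lemma 3.3 is a statement about $m$ orderings. For every pair $p,q$ and every $1\le K\le r$, all but an $O(1/K)$ fraction of the orderings keep the points between $p$ and $q$ within distance $O(K|pq|)$ of $p$. The proof uses this for all $K$ simultaneously.

The construction of [CHJ20] also permutes subcells, so that any two of them become adjacent. We do not need that step, because the dynamic program tries every pair of portals.

## 4. Applications

### 4.1. Euclidean TSP

Let $N_i$ denote the number of nonempty unshifted cells of side $2^i$. If the points have a tour of length $x$, then cutting it into pieces of length $2^i$ shows that
$$N_i=O(1+x/2^i).\tag{4.1}$$
We round the input so that even the uncompressed quadtree has linear size.

**Lemma 4.1.** *Consider $n$ points, not all equal, with optimal tour length $\mathrm{OPT}$. In $O(rn)$ time, one can move them by a total distance of $O(\mathrm{OPT}/r)$ so that the following holds after scaling. The points lie in $\{0,\dots,\Delta-1\}^d$, where $2\le\Delta\le2rn$ is a power of two, and $N_i\le2rn/2^i$ for $0\le i\le\log\Delta$.*

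*Proof.* Let $L$ be the power of two with $rn\le L<2rn$. Translate and scale the input so that a smallest enclosing axis-parallel cube is $[0,L/2]^d$. Then $\mathrm{OPT}\ge L$. Put
$$\Gamma=\max_{0\le i\le\log L}2^iN_i.$$
We have $L\le\Gamma\le nL$, and $\Gamma=O(\mathrm{OPT})$ by (4.1).

Let $g$ be the largest power of two with $g\le\Gamma/(rn)$, so $1\le g\le L/r$. Move each point to the lowest corner of its cell of side $g$. The total movement is $O(ng)=O(\mathrm{OPT}/r)$. Now divide all coordinates by $g$, and set $\Delta=L/g$. The number of nonempty cells of level $i$ becomes at most $\Gamma/(g2^i)\le2rn/2^i$.

To compute $\Gamma$, round the coordinates down to integers, interleave their bits using a table of size $L$, and radix sort into Z-order. For two consecutive points, the highest level separating them is given by the highest set bit in the exclusive-ors of their coordinates. A second table provides this bit. Finally, $N_i$ is one more than the number of consecutive pairs separated at level $i$. ∎

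**Theorem 4.2.** *For every fixed $d\ge2$, a $(1+\varepsilon)$-approximate traveling salesman tour of $n$ points in $\mathbb R^d$ can be computed deterministically in $2^{O(1/\varepsilon^{d-1})}n$ time.*

*Proof.* Let $r=\Theta(1/\varepsilon)$ be a sufficiently large power of two. The algorithm is as follows.

1. Apply Lemma 4.1, and let $P$ be the set of resulting grid points.
2. Build the backbone $G$.
3. For $j=0,\dots,h$, compute the cells of level $j$ and the leaders $\Lambda_j$ for all $m$ shifts. If $j<h$, choose $b_j$ so that $\xi_j\le0$.
4. Run the dynamic program of Lemma 3.14(A) on each $\mathcal T_s$, and keep the lightest output.
5. Take an Euler tour of this multigraph, shortcut it, and replace each grid point by the input points that were moved to it.

Step 3 is possible by Lemma 3.9, and it yields a balanced offset. Apply Theorem 3.15 to a shortest tour of $P$. It provides a conforming connected multigraph with even degrees and weight $(1+O(1/r))\tau$, and step 4 does at least as well. Moving the points in steps 1 and 5 changes tour lengths by $O(\mathrm{OPT}/r)$. The output thus has length $(1+O(1/r))\,\mathrm{OPT}$.

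For the running time, an unshifted cell meets at most $2^d$ shifted cells of the same level. So every tree has $O(rn/2^j)$ nodes of level $j$, and $O(rn)$ nodes in all.

The cells handled at level $j$, including those defining bundles, have integer indices of magnitude $r^{O(1)}n/2^j$. Radix sorting therefore finds all parents, nearby cells and bundles at this level in $r^{O(1)}n/2^j$ time. Each chain test involves $O(1)$ cells. By Lemmas 3.6(C) and 3.8, there are $r^{O(1)}$ candidates per node. Hence steps 1–3 take $r^{O(1)}n$ time.

The sites of a node are found among its $r^{O(1)}$ descendants within $O(\log r)$ levels. Step 4 therefore takes $2^{O(r^{d-1})}n$ time, and step 5 is linear in the size of its input. ∎

### 4.2. Dynamic TSP

Apart from the offset, the whole construction is local. The bits of the offset can be repaired lazily, because spoiling a level that has many cells takes many updates.

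**Theorem 4.3.** *Let $P\subseteq\{0,\dots,\Delta-1\}^d$ be initially empty and undergo insertions and deletions. One can deterministically maintain a number between $\tau$ and $(1+\varepsilon)\tau$, where $\tau$ is the current optimal tour length, in $2^{O(1/\varepsilon^{d-1})}\log^4\Delta$ amortized time per update.*

*Proof.* We may assume $\Delta=2^h$, and we take $r=\Theta(1/\varepsilon)$. Store the unshifted quadtree, the backbone, and the trees $\mathcal T_s$ with their leaders and dynamic programming tables. Cells are located using balanced search trees. The data at a node can be recomputed from lower levels and from the backbone in $2^{O(r^{d-1})}h$ time. We report the smallest value at a root, which is a valid answer whenever the offset is balanced.

First keep the offset fixed. By Lemma 3.6(D), the data at a node of level $j$ depends only on the points within distance $O(2^j)$ of it. An update thus affects $O(1)$ nodes per level in each tree, and we recompute them bottom-up. By Lemma 3.8, the update changes $\xi_j$ by $O(r^{d-1}2^j)$.

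To *rebuild from level $j$* means to choose $b_j,\dots,b_{h-1}$ afresh by Lemma 3.9, and to recompute the shifted trees above level $j$. This does not affect $\xi_i$ for $i<j$. Whenever $b_j$ is chosen, record the current value $\bar N_j$ of $N_j$, and set
$$q_j=\Bigl\lfloor\frac{\bar N_j}{c\,r^{d-1}h}\Bigr\rfloor,$$
where $c$ is a large constant. Level $j$ *expires* once more than $q_j$ further updates have occurred. After each update, we rebuild from the lowest expired level, if there is one.

We claim that afterwards $\xi_j\le\tau/h$ for every $j$, so the offset is balanced. If $q_j=0$, then $b_j$ has just been chosen and $\xi_j\le0$. Otherwise $\bar N_j\ge c$, and at least $\bar N_j/2$ cells of level $j$ are still nonempty. By (4.1), $\tau=\Omega(2^j\bar N_j)$. Hence, for $c$ large enough,
$$\xi_j\le O(q_jr^{d-1}2^j)=O\bigl(2^j\bar N_j/(ch)\bigr)\le\tau/h.$$

When level $j$ expires, it has $O((q_j+1)r^{d-1}h)$ nonempty cells, and the same bound holds for every higher level. The rebuild thus costs $(q_j+1)2^{O(r^{d-1})}h^3$. We charge this to the $q_j+1$ updates since $b_j$ was chosen. Each update is charged at most once per level, which gives the stated bound. ∎

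### 4.3. Minimum-weight perfect matching

In this subsection, $P$ is a set of $n$ points in $\mathbb R^d$, with $n$ even. Let $\mathrm{opt}(P)$ be the minimum weight of a perfect matching, and $\mathrm{mst}(P)$ that of a spanning tree.

**Lemma 4.4.** *A perfect matching of weight at most $\mathrm{opt}(P)+O(\mathrm{mst}(P)/r)$ can be computed deterministically in $2^{O(r^{d-1})}n$ time.*

*Proof.* Run steps 1–3 from the proof of Theorem 4.2. The shortest tour has length $O(\mathrm{mst}(P))$, so the total movement is $O(\mathrm{mst}(P)/r)$.

Let $T$ be the set of grid points that received an odd number of input points. The image of an optimal matching has $T$ as its set of odd-degree vertices, and can be shortcut to a perfect matching of $T$. Apply Theorem 3.15 to a minimum-weight matching of $T$, and run Lemma 3.14(B) on all the trees. We obtain a multigraph with odd-degree set $T$ whose weight is within the claimed bound.

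Join each input point to its grid point. Now the odd-degree vertices are exactly the input points. Decompose the edges into trails and cycles, and match the two ends of each trail. ∎

The spanning tree may be far heavier than the matching, so we first split the input. We use the moat growing of Goemans and Williamson [GW95], with edges split in half as in [CHLP01]. The second run below is the prize-collecting clustering of Bateni, Hajiaghayi and Marx [BHM11].

**Moat growing.** Compute a 2-spanner $H$ of $P$ with $O(n)$ edges, in $O(n\log n)$ time [CK93]. Start with a partition of $P$ into *clusters*. A rule declares each cluster active or inactive, and an inactive cluster stays inactive until it is merged. Every active cluster $S$ increases a variable $y_S$, initially zero, at unit rate.

Suppose an edge $uv$ of $H$ joins two clusters, the cluster of $u$ is active, and $\sum_{S\ni u}y_S=|uv|/2$. (Sums range over past and present clusters.) Then we choose $uv$ and merge the two clusters into a new one. The process ends when no cluster is active.

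Finally, scan the chosen edges in reverse order. Delete $uv$ if the cluster of $v$ was inactive when $uv$ was chosen and no other remaining edge leaves that cluster. Let $R$ be the set of remaining edges.

**Lemma 4.5.** *(A) For any $p,q\in P$, the sum of $y_S$ over the clusters separating $p$ from $q$ is at most $2|pq|$. (B) $w(R)\le4\sum_Sy_S$. (C) With either rule used below, the process takes $O(n\log n)$ time.*

The proof is in Appendix A.3.

**Theorem 4.6.** *For every fixed $d\ge2$, a $(1+\varepsilon)$-approximate minimum-weight perfect matching of $n$ points in $\mathbb R^d$ can be computed deterministically in $O(n\log n)+2^{O(1/\varepsilon^{2d-2})}n$ time.*

*Proof.* Let $M^*$ be an optimal matching, of weight $\mathrm{opt}$. By Lemma 4.5(A), in any run, the clusters left by an edge of $M^*$ have total $y$-value at most $2\,\mathrm{opt}$.

*First run.* Start from singletons, and let a cluster be active when its size is odd. Every odd cluster is left by $M^*$, so $w(R)\le8\,\mathrm{opt}$.

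All components of $R$ have even size. This holds before the deletions, and each deletion preserves it, as it removes the only edge leaving an even set. Double each component, shortcut it to a cycle, and take the lighter set of alternate edges. This gives a perfect matching $M_0$ with $w(M_0)\le8\,\mathrm{opt}$.

*Second run.* Start with the edges of $M_0$ as clusters, and give each $e\in M_0$ a budget of $|e|/\varepsilon$. A cluster is active while one of its members has budget left, and it pays for its growth from such a member. Thus $\sum_Sy_S=w(M_0)/\varepsilon$.

Let $P_1,\dots,P_k$ be the vertex sets of the components of $R\cup M_0$. Each has even size, and $\sum_i\mathrm{mst}(P_i)=O(\mathrm{opt}/\varepsilon)$. We claim that
$$\sum_i\mathrm{opt}(P_i)\le(1+4\varepsilon)\,\mathrm{opt}.$$

For $e\in M_0$, let $C(e)$ be the first inactive cluster containing $e$. The entire budget of $e$ was spent on clusters $S$ with $e\subseteq S\subseteq C(e)$. Decompose $M^*\cup M_0$ into alternating cycles, where a common edge counts as a cycle of length two. Let $Q$ be the set of $e\in M_0$ whose cycle is not contained in $C(e)$.

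For $e\in Q$, the cycle leaves every cluster that $e$ paid for. It does so along an edge of $M^*$, since no edge of $M_0$ leaves a cluster. Therefore $w(Q)/\varepsilon\le2\,\mathrm{opt}$.

Now let $e,f\in M_0\setminus Q$ lie on the same cycle. Then $f\subseteq C(e)$ and $e\subseteq C(f)$, so $C(e)=C(f)$. Before the deletions, $e$ and $f$ are thus joined by a simple path of chosen edges and edges of $M_0$. Every inactive cluster contains both $e$ and $f$ or neither, so the path crosses its boundary an even number of times. Hence no edge of the path is deleted, and $e$ and $f$ lie in the same $P_i$.

On each cycle, replace each stretch between consecutive edges of $M_0\setminus Q$ by a single edge. These new edges, together with $Q$, form a perfect matching of weight at most $\mathrm{opt}+2w(Q)$. Each of its edges lies inside one $P_i$, which proves the claim.

Finally, apply Lemma 4.4 to each $P_i$ with $r=\Theta(1/\varepsilon^2)$. The total weight is $(1+O(\varepsilon))\,\mathrm{opt}$, and rescaling $\varepsilon$ completes the proof. ∎

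**Remark.** The floor function is applied to real input coordinates only $O(n)$ times, in Lemma 4.1. Each application can be replaced by binary search. For fixed $\varepsilon$, Theorem 4.6 thus matches the $\Omega(n\log n)$ lower bound in the algebraic model [GK86].

## 5. Conclusion

We showed that $O(1/\varepsilon)$ quadtrees, positioned by one greedy pass over the levels, can replace the random shift for Euclidean TSP with no loss in the running time bound. Two questions remain. Can the dynamic bound be made worst-case and independent of $\Delta$? Can matching be approximated in $O(n\log n)$ time with polynomial dependence on $1/\varepsilon$?

## A. Proofs

### A.1. Proof of Lemma 3.11 (packing)

Reversing all edges preserves 2-optimality, so it suffices to count edges whose tail is in the cube. Partition the cube into $O(1)$ pieces of diameter at most $a/4$. Partition the unit sphere of directions into $O(1)$ pieces of diameter at most $1/4$.

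Suppose two edges $(p,q)$ and $(p',q')$, of lengths $\lambda\ge\lambda'>a$, have their tails in the same piece and their directions in the same piece. Then
$$|qq'|\le|pp'|+(\lambda-\lambda')+\lambda'/4.$$
Hence $|pp'|+|qq'|\le a/2+\lambda-3\lambda'/4<\lambda$, contradicting 2-optimality. ∎

### A.2. Proof of Lemma 3.14 (dynamic programming)

We prove (A). Let $\Box$ be a node, and let $S\subseteq P\cap\Box$ be nonempty. A *partial solution* for $(\Box,S)$ is a multigraph $A$ on $P\cap\Box$ in which every point outside $S$ has even degree and every component meets $S$. We store only its weight, its parities on $S$, the partition of $S$ induced by its components, and pointers for reconstructing it.

A *completion* of $A$ is a multigraph $B$ on $P$, with no edge incident to $(P\cap\Box)\setminus S$, such that $A+B$ is connected and has even degrees.

**Reducing a family.** Any family of partial solutions has a subfamily of size at most $4^{|S|}$ with the following property: a completion of any member also completes a retained member of no greater weight.

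To see this, associate a $0/1$ vector with each partition of $S$. Its coordinates are the $2^{|S|-1}$ unordered bipartitions of $S$, allowing an empty side. It has a 1 at each bipartition that splits no part. The inner product of two such vectors is $2^{c-1}$, where $c$ is the number of parts in the join of the two partitions. So it is odd exactly when the two partitions together connect $S$.

Group the partial solutions by their parities on $S$, and scan each group in order of increasing weight. Retain a member if its vector is linearly independent, over $\mathrm{GF}(2)$, of those already retained in the group.

Suppose $B$ completes $A$. Then the vector of $A$ has odd inner product with the vector of the partition that $B$ induces on $S$. By linearity, the same holds for some retained $A'$ in the same group with $w(A')\le w(A)$. So $A'+B$ connects $S$ and has even degrees. Every point of $\Box$ reaches $S$ in $A'$, and every other point reaches $S$ in $B$. Thus $B$ completes $A'$. The reduction takes time polynomial in $2^{|S|}$ and the size of the family.

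**The tables.** Each node stores a reduced family for each of its portal sets. A leaf stores the empty graph. At an internal node $\Box$, do the following for every choice of one portal set per child, where $U$ is the union of the chosen sets.

1. Form all unions of one stored partial solution per child. These are partial solutions for $(\Box,U)$.
2. For each pair of points of $U$ in turn, extend every member by zero, one or two copies of that edge, and reduce.
3. For each portal set $S\subseteq U$ of $\Box$, collect the members that are partial solutions for $(\Box,S)$.

Finally, reduce the collection for each $S$. By Lemma 3.13, $|U|=O(r^{d-1})$ and there are $2^{O(r^{d-1})}$ choices. So the node takes $2^{O(r^{d-1})}$ time.

**Correctness.** Let $F$ be conforming and connected, with even degrees. Its restriction $F[\Box]$ is a partial solution for $(\Box,\partial_F(\Box))$. We claim that every completion $B$ of $F[\Box]$ also completes a stored partial solution for this pair, of no greater weight.

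The proof is by induction, and leaves are immediate. Choose the portal set $\partial_F(\Box')$ for each child $\Box'$. Their union $U$ contains $\partial_F(\Box)$, as well as both endpoints of every edge of $F$ between different children.

In $F[\Box]+B$, the edges outside $F[\Box']$ form a completion of $F[\Box']$. By induction, we can replace these restrictions by stored partial solutions, one child at a time. This gives a member of the family in step 1.

In step 2, add each edge between children with its multiplicity in $F$, and add no other edges. At every reduction, $B$ and the edges not yet added form a completion, so a suitable member is retained. The final member is completed by $B$. It is therefore a partial solution for $(\Box,\partial_F(\Box))$, and step 3 collects it. The last reduction preserves the claim.

At the root, the portal set is a single point, so partial solutions are exactly the connected multigraphs with even degrees. Taking $B$ empty proves (A).

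For (B), prescribe the parities outside $S$ accordingly, and at the root also the parity of its representative. Ignore connectivity, and retain only the lightest member for each parity vector. ∎

### A.3. Proof of Lemma 4.5 (moat growing)

(A) For an edge $uv$ of $H$, the clusters containing $u$ but not $v$ have total $y$-value at most $|uv|/2$. The same holds with $u$ and $v$ exchanged. A cluster separating $p$ from $q$ separates the endpoints of some edge on their spanner path, and this path has length at most $2|pq|$.

(B) Let $\deg_R(S)$ be the number of edges of $R$ leaving $S$. Half of each chosen edge is covered by clusters that it leaves, so $w(R)\le2\sum_Sy_S\deg_R(S)$.

An inactive cluster has $\deg_R(S)\ne1$. Indeed, if it is never merged, no chosen edge leaves it. Otherwise, the edge that merges it is kept exactly when a later edge leaving it is kept.

At any moment, the edges of $R$ between current clusters form a forest on those clusters, and no leaf of this forest is inactive. So the active clusters have average degree at most 2. Integrating over time gives $\sum_Sy_S\deg_R(S)\le2\sum_Sy_S$.

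(C) Each cluster keeps its half-edges in a mergeable heap, keyed by remaining slack, with lazy additive offsets. It also keeps its parity or its total remaining budget. A global heap holds the next event of each active cluster. Each half-edge is extracted at most once, and is discarded if it has become internal. There are $O(n)$ extractions, merges and deactivations, each taking $O(\log n)$ time.

In the reverse scan, whenever an edge is kept, mark the clusters containing either endpoint. Walk upward from the initial clusters, and stop at a cluster that is already marked. When the scan reaches the edge that merged a cluster, that cluster is marked exactly if a later kept edge leaves it. Each cluster is marked at most once, so the scan takes $O(n)$ time. ∎
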